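\documentclass[a4paper,10pt]{article}

\usepackage[english]{babel}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}

\def\Qset{\mathbf{Q}}
\def\Zset{\mathbf{Z}}
\def\Nset{\mathbf{N}}
\def\Rset{\mathbf{R}}
\def\Fset{\mathbf{F}}
\def\Kset{\mathbf{K}}
\def\Qbar{\overline{\mathbf{Q}}}
\def\Gal{\mathrm{Gal}}

\def\pf{\noindent{\it Proof. }}
\def\rmk{\noindent{\it Remark. }}
\def\qed{\hfill$\square$\medskip}

\title{Hilbert irreducibility at $S$-unit points\\ and power sums with independent indices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove a Hilbert irreducibility theorem at $S$-unit points which are small at one place. The rank is arbitrary and, unlike in the theorem of Corvaja and Zannier~\cite{CZ05}, the coordinates need not have comparable heights. We deduce that a recurrence with a dominant root has, under mild conditions, only finitely many non-trivial square classes, that $(a^m-1)(b^n-1)$ is a non-zero square only finitely often with $a^m\ne b^n$, and that $2^n+3^n$ is a universal Hilbert sequence in any number of independent indices. We close with an equation which stays out of reach.
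\end{abstract}

\section{Introduction}

Let $K$ be a number field and let $h$ be the absolute logarithmic height. A \emph{power sum} over $K$ is a sequence
\[
U_n=c_1\alpha_1^n+\cdots+c_s\alpha_s^n\qquad(n\ge0),
\]
where $s\ge2$, the $c_j$ and $\alpha_j$ lie in $K^*$, and no quotient $\alpha_i/\alpha_j$ with $i\ne j$ is a root of unity. The root $\alpha_1$ is \emph{dominant} at a place $v$ if $|\alpha_1|_v>|\alpha_j|_v$ for all $j\ge2$. For $s=2$ such a place always exists. Two terms lie in the same \emph{square class} if
\begin{equation}\label{eq:square}
U_mU_n=y^2,\qquad m<n,\quad y\in K^*.
\end{equation}
Square classes have been studied for Lucas sequences \cite{Ri89,MR98}, by means of divisibility properties which a general power sum does not have. As far as we know, finiteness has remained open for~(\ref{eq:square}) in general, and even for $(2^m-1)(3^n-1)=y^2$ with $m,n\ge1$. Equations of this kind with a single index are treated in \cite{CZ98,LW02}. For several indices there are results of Brindza, Liptai and Szalay~\cite{BLS98} and of Fuchs~\cite{Fu09}, under restrictions on the relative size of the indices.

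The usual approach is to divide by the dominant terms and to regard $y$ as the value of an algebraic power series at the point with coordinates $(\alpha_j/\alpha_1)^m$ and $(\alpha_j/\alpha_1)^n$. Corvaja and Zannier obtained the following from the Subspace Theorem; it is a special case of \cite[Th.~1]{CZ05}.

\begin{prop}\label{prop:CZ}
Let $S$ be a finite set of places of $K$, let $v\in S$, and let $\varphi\in\Qbar[[X_1,\dots,X_n]]$ be integral over $K[X]$. Consider a sequence of points $x\in(\mathcal O_S^*)^n$ tending $v$-adically to the origin, such that $\varphi(x)\in K$ and
\begin{equation}\label{eq:comparable}
\max_i h(x_i)=O\bigl(\min_i(-\log|x_i|_v)\bigr).
\end{equation}
Then the sequence lies in finitely many translates of algebraic subgroups, on each of which $\varphi$ coincides with a polynomial.
\end{prop}

Condition~(\ref{eq:comparable}) forces the $h(x_i)$ to be of the same order, so nothing follows for~(\ref{eq:square}) when $m\to\infty$ and $m/n\to0$. In that range the number to be approximated involves $\sqrt{U_m}$. Its height is small, but it lies in no fixed number field, so theorems with moving targets such as~\cite{Vo96} do not apply. For perfect powers with four binary digits, Corvaja and Zannier~\cite{CZ13} got round this with explicit Pad\'e approximations; see \cite{WX26,DNR26} for recent work on that problem.

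In \S\ref{s:method} we prove an irreducibility theorem (Theorem~\ref{thm:main}) in which each coordinate is only required to be small in terms of its \emph{own} height. The equations above are solved in \S\ref{s:appl}. All the results are unconditional.

\section{Description of the method}\label{s:method}

We sort the coordinates by the size of their heights. We attach to each size a cover with a rational point above the origin, the coordinates of lower height serving as coefficients, and we show that the fibre of the product of these covers is irreducible. The auxiliary function is Runge's, as in the irreducibility theorems of Sprind\v{z}uk and Bombieri (see~\cite{Bo83}). Following Roth, it is built on many solutions at once, and its index is controlled by Faltings' product theorem, as in~\cite{FW94}. An ultrapower does the bookkeeping; for earlier uses of this device in Hilbert irreducibility, see \cite{We82,Ya87}.

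\subsection{Notation and three lemmas}

Fix a non-principal ultrafilter on the set of integers $\nu\ge1$. Limits in $\nu$ are taken along it, and ``for most $\nu$'' means on a set belonging to it. For a number field $K\subset\Qbar$, let $\widehat K$ be the field of sequences $(a_\nu)$ in $K$, two sequences being identified if they agree for most $\nu$. Let $\Kset$ be the union of all the $\widehat K$. It contains $\Qbar$ as the field of \emph{constants}, and $\widehat K$ and $\Qbar$ are linearly disjoint over $K$. By Northcott's theorem, $a\in\Kset$ is constant if and only if $\lim h(a)<\infty$.

Let $\Gamma\subset\Kset^*$ be the group of sequences with values in some finitely generated subgroup of $\Qbar^*$. It is divisible and contains $\Qbar^*$. A \emph{scale} is a sequence $T$ of positive real numbers with $\lim T=\infty$. We put
\[
\Kset_T=\{a\in\Kset:\ \lim h(a)/T=0\}.
\]
This is a field which contains $\Qbar$ and is algebraically closed in $\Kset$. Finally, fix an extension $|\cdot|$ to $\Qbar$ of the usual or of a $p$-adic absolute value.

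\begin{defi}
An element $x\in\Gamma$ is \emph{small} if $\lim h(x)=\infty$ and $\lim\log|x|/h(x)<0$. A \emph{block of scale $T$} is a tuple $t=(t_1,\dots,t_n)\in\Gamma^n$, $n\ge1$, such that
\[
\lim h(t_i)/T<\infty,\qquad \lim\log|t_i|/T<0\qquad(1\le i\le n),
\]
and $t^\mu\notin\Kset_T$ for every non-zero $\mu\in\Zset^n$.
\end{defi}

\begin{lem}\label{lem:indep}
Let $F$ be $\Qbar$ or $\Kset_T$, and let $t\in\Gamma^n$ satisfy $t^\mu\notin F$ for all $\mu\ne0$. Then $t_1,\dots,t_n$ are algebraically independent over $F$.
\end{lem}
\pf By a theorem of Evertse \cite[Th.~1]{Ev84}, if $y_0+\dots+y_k=0$ in $S$-integers of $K$ and no proper subsum vanishes, then
\[
h(y_0:\dots:y_k)\le C\Bigl(1+\sum_i\sum_{w\in S}\log|y_i|_w\Bigr),\qquad C=C(K,S,k).
\]
Take a relation $\sum a_\mu t^\mu=0$ with $a_\mu\in F^*$ and as few terms as possible. Clearing the denominators of the $a_\mu$ for each $\nu$, we get $h(t^{\mu-\mu'})=O(1+\sum h(a_\mu))$ for two distinct exponents $\mu,\mu'$. So $t^{\mu-\mu'}\in F$, a contradiction. \qed

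The absolute values $|\cdot|_w$ of a number field are normalized so that $h(a)=\sum_w\log^+|a|_w$, and each is extended to $\Qbar$. The height of a polynomial is the projective height of its coefficients. For a multi-index $\lambda$, we write $|\lambda|$ for the sum of its entries. The next lemma is a form of Eisenstein's theorem.

\begin{lem}\label{lem:Eis}
Let $f\in K[Z_1,\dots,Z_n,Y]$ be monic in $Y$, of total degree at most $D$, with $f(0,Y)$ separable. There are numbers $R_w\ge1$, almost all equal to $1$, with
\[
\sum_w\log R_w\le C(n,D)\,(1+h(f)),
\]
such that for every root $\varphi\in\Qbar[[Z]]$ of $f$ and every $0\le\kappa\le D$, the coefficient of $Z^\lambda$ in $\varphi^\kappa$ has $w$-adic absolute value at most $R_w^{|\lambda|+1}$.
\end{lem}
\pf Put $a=\varphi(0)$ and $G=Y-f(Z,a+Y)/\partial_Yf(0,a)$. Then $\psi=\varphi-a$ satisfies $\psi=G(Z,\psi)$, and the monomials $1$ and $Y$ do not occur in $G$. Using the discriminant of $f(0,Y)$ to bound $\partial_Yf(0,a)$ from below, we find $B_w\ge1$, independent of $a$, which bound $a$ and the coefficients of $G$ and satisfy $\sum\log B_w=O(1+h(f))$. By induction, the coefficient of $Z^\lambda$ in $\psi$ is a universal polynomial of degree less than $2|\lambda|$ in the coefficients of $G$. This polynomial has coefficients in $\Nset$, whose sum grows at most exponentially in $|\lambda|$ by the analytic implicit function theorem. The bound for $\varphi$ and its powers follows. \qed

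Let $Q$ be a polynomial in groups of variables $Z_1,\dots,Z_k$. Its \emph{index} at a point $t$, with respect to $D_1,\dots,D_k$, is the least value of $\sum_b|\beta_b|/D_b$ for which $\partial^\beta Q(t)\ne0$. We use Faltings' product theorem~\cite{Fa91} in the following form.

\begin{lem}\label{lem:product}
Given $k\ge2$, the number of variables and $\sigma>0$, there is a constant $C$ with the following property. Let $D_b$ be positive integers with $D_b\ge CD_{b+1}$. Let $Q\in K[Z_1,\dots,Z_k]$ be non-zero, of degree at most $D_b$ in $Z_b$, and of index at least $\sigma$ at a $K$-point $(t_1,\dots,t_k)$. Then for some $b$ there is a non-zero $G\in K[Z_b]$ with
\[
G(t_b)=0,\qquad \deg G\le C,\qquad D_b\,h(G)\le C\,(h(Q)+D_1).
\]
\end{lem}
\pf By \cite[\S1, Corollary]{Ev95}, the point lies in a product of projective varieties $V_b$, at least one of which is a proper subvariety. Their degrees, and the degree over $K$ of their field of definition, are bounded, and $D_bh(V_b)=O(h(Q)+D_1)$. The Chow form of a proper $V_b$ yields a non-zero polynomial vanishing on $V_b$, of bounded degree and of height $O(h(V_b)+1)$. Let $G$ be its norm to $K$. \qed

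\subsection{Products of covers}

\begin{prop}\label{prop:key}
Let $T_1,\dots,T_r$ be scales with $\lim T_g/T_{g+1}=0$, and let $t_g$ be a block of scale $T_g$. Let $f_g\in\Kset_{T_g}[Z_g,Y]$ be irreducible and monic in $Y$, and suppose that $f_g(0,Y)$ is separable and has a root $a_g\in\Kset_{T_g}$. Then
\[
L_r=\Kset[Y_1,\dots,Y_r]/\bigl(f_1(t_1,Y_1),\dots,f_r(t_r,Y_r)\bigr)
\]
is a field.
\end{prop}
\pf The absolutely irreducible factors of $f_g$ are conjugate, so they all vanish at $(0,a_g)$. Since $a_g$ is a simple root, $f_g$ is absolutely irreducible. By Lemma~\ref{lem:indep}, its discriminant does not vanish at $t_g$. Put $d=\prod_g\deg_Yf_g$.

Suppose that $L_r$ is not a field, so that $d\ge2$. Choose $K$ such that all the data, and a pair of zero divisors of $L_r$, are defined over $\widehat K$. Then the following hold for most $\nu$: each $f_{g,\nu}$ is absolutely irreducible; $f_{g,\nu}(0,Y)$ and $f_{g,\nu}(t_{g,\nu},Y)$ are separable; and $\Gal(\Qbar/K)$ is \emph{not transitive} on the set $\mathcal Y_\nu$ of the $d$ solutions of
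\[
f_{1,\nu}(t_{1,\nu},y_1)=\dots=f_{r,\nu}(t_{r,\nu},y_r)=0.
\]
Let $v$ be the place of $K$ given by $|\cdot|$, and extend $|\cdot|_v$ to $\Qbar$ accordingly. Let $S$ be a finite set of places, containing $v$ and the archimedean ones, such that the coordinates of all the $t_{g,\nu}$ are $S$-units.

\medskip\noindent\emph{1. Choice of the parameters.} Number the coordinates of all the blocks together as $t^{(1)},\dots,t^{(n)}$, where $t^{(i)}$ belongs to the block $g(i)$. For $w\in S$ put
\[
e_i=-\lim\frac{\log|t^{(i)}|_v}{T_{g(i)}}>0,\qquad q_{i,w}=\lim\frac{\log|t^{(i)}|_w}{e_iT_{g(i)}},\qquad e=\min_i e_i.
\]
Then $q_{i,v}=-1$ and, by the product formula, $\sum_{w\ne v}q_{i,w}=1$.

Apply Lemma~\ref{lem:Eis} to $f_{g,\nu}(t_{g,\nu}(1+V),Y)$, where $V$ is a tuple of new variables and the product is taken coordinatewise. There is $C_0>0$ such that, for most $\nu$, the resulting numbers $R'_w$ satisfy $\sum_w\log R'_w\le C_0T_{g,\nu}$. Choose $\delta,\gamma\in(0,1)$ and $\sigma$ with
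\[
(1+\delta)^n(d-1)<d,\qquad \gamma\max_i\sum_{w\in S}|q_{i,w}|\le\frac\delta4,\qquad \sigma=\frac{\delta}{4C_0},
\]
and then $m\ge2$ so large that
\begin{equation}\label{eq:m}
4\,[K:\Qset]\,(d-1)^m(1+\delta)^{mn}(mn+1)^n\le\gamma^nd^m.
\end{equation}
Put $C_1=2d^m/e$. Let $C_2$ be the constant of Lemma~\ref{lem:product} for $mr$ groups, $mn$ variables and the index $\sigma/C_1$. There is $\eta_0>0$ such that, for most $\nu$, no non-zero polynomial over $K$ of degree $\le C_2$ and height $\le\eta_0T_{g,\nu}$ vanishes at $t_{g,\nu}$. Indeed, otherwise those of least height would define a polynomial over $\Kset_{T_g}$ vanishing at $t_g$, contrary to Lemma~\ref{lem:indep}.

Let $\eta>0$ be sufficiently small. From now on, implied constants may depend on what has been chosen before $\eta$, and on nothing else. We pick successively $\nu_1,\dots,\nu_m$ having all the properties above. For a pair $b=(j,g)$, write $T_b$, $t_b$, $f_b$, $a_b$, $R'_{b,w}$ for the data of the block $g$ at $\nu_j$, and take new variables $Z_b,Y_b$. Order the pairs lexicographically. The point $t=(t_b)_b$ has $mn$ coordinates $t_{j,i}=t^{(i)}_{\nu_j}$, to which we give the weights $E_{j,i}=e_iT_{(j,g(i))}$. The $\nu_j$ can be picked so that
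\begin{gather}
T_b\ge1/\eta,\qquad T_{b}\le\eta T_{b'}\ \ (b<b'),\qquad h(f_b)\le\eta T_b,\label{eq:scales}\\
\bigl|\log|t_{j,i}|_w-q_{i,w}E_{j,i}\bigr|\le\eta E_{j,i}\qquad(w\in S).\label{eq:logs}
\end{gather}
For $\lambda\in\Nset^{mn}$, write $E\cdot\lambda=\sum E_{j,i}\lambda_{j,i}$. By~(\ref{eq:scales}),
\begin{equation}\label{eq:cheap}
\sum_b|\lambda_b|\,(1+h(f_b))=O(\eta\,E\cdot\lambda).
\end{equation}
Lastly, let $M$ be large in terms of all the preceding choices. Any quantity which is independent of $M$, or grows like $\log M$, is then at most $\eta M$.

\medskip\noindent\emph{2. The auxiliary polynomial.} A \emph{branch} is a tuple $\varphi=(\varphi_b)_b$ in which $\varphi_b\in\Qbar[[Z_b]]$ is a root of $f_b$. We call it \emph{ordinary} if for every $j$ there is a $g$ with $\varphi_{(j,g)}(0)\ne a_{(j,g)}$. There are $d^m$ branches. Among them $(d-1)^m$ are ordinary, and these are permuted by $\Gal(\Qbar/K)$. Put
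\begin{align*}
\Lambda&=\Bigl\{\lambda\in\Nset^{mn}:\ (1-\gamma)\frac Mn\le\sum_jE_{j,i}\lambda_{j,i}\le\frac Mn\ \text{ for } 1\le i\le n\Bigr\},\\
\Lambda'&=\{\lambda\in\Nset^{mn}:\ E\cdot\lambda<(1+\delta)M\}.
\end{align*}
Comparing volumes, we see that as $M\to\infty$ the ratio $\#\Lambda'/\#\Lambda$ tends to
\[
\frac{(1+\delta)^{mn}}{(1-(1-\gamma)^m)^n}\cdot\frac{n^{mn}\,m!^n}{(mn)!}\le\frac{(1+\delta)^{mn}(mn+1)^n}{\gamma^n}.
\]
Here we used that $n^{mn}$ is a sum of at most $(mn+1)^n$ multinomial coefficients, the largest being $(mn)!/m!^n$. We look for
\[
P=\sum_{\lambda\in\Lambda}\ \sum_{0\le\kappa_b<\deg_Yf_b}p_{\lambda,\kappa}Z^\lambda Y^\kappa,\qquad p_{\lambda,\kappa}\in\Zset,
\]
such that $P(Z,\varphi)$ contains no monomial $Z^\lambda$ with $\lambda\in\Lambda'$ when $\varphi$ is ordinary.

There are $N=d^m\#\Lambda$ unknowns. Together with their conjugates over $\Qset$, the equations number at most $[K:\Qset](d-1)^m\#\Lambda'$, which is at most $N/2$ by~(\ref{eq:m}). Each has height $O(\eta M)$, by Lemma~\ref{lem:Eis} and~(\ref{eq:cheap}). Their solution space is therefore defined over $\Qset$, of dimension at least $N/2$ and of logarithmic height $O(N\eta M)$. Siegel's lemma~\cite{BV83} gives a solution $P\ne0$ with $\log\max|p_{\lambda,\kappa}|_\infty=O(\eta M)$.

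\medskip\noindent\emph{3. The index.} The ring $K[Z,Y]/(f_b(Z_b,Y_b))_b$ is free of rank $d^m$ over $K[Z]$. It is a domain, since the $f_b$ are absolutely irreducible. So the norm $Q\in K[Z]$ of $P$ is non-zero. Writing $Q$ as the determinant of multiplication by $P$, we obtain
\[
h(Q)=O(\eta M),\qquad \deg_{Z_b}Q\le D_b:=\lfloor C_1M/T_b\rfloor.
\]
By~(\ref{eq:scales}), consecutive $D_b$ have ratio at least $1/(2\eta)\ge C_2$, and every $D_b$ is $O(\eta M)$. If $Q$ had index at least $\sigma/C_1$ at $t$, then Lemma~\ref{lem:product} would give a polynomial of degree $\le C_2$ and height $O(\eta T_b)$ vanishing at some $t_b$. For small $\eta$ this contradicts the choice of $\eta_0$. Hence $Q(t(1+V))$ contains a monomial $V^\beta$ with
\begin{equation}\label{eq:beta}
\sum_b|\beta_b|\,T_b<\sigma M.
\end{equation}

By Lemma~\ref{lem:Eis}, (\ref{eq:scales}) and~(\ref{eq:logs}), all the branches converge $v$-adically in a polydisc around the origin which contains $t$ in its interior. Thus $\varphi\mapsto\varphi(t)$ is a bijection from the branches to $\mathcal Y=\prod_j\mathcal Y_{\nu_j}$. In each $\mathcal Y_{\nu_j}$, choose a Galois orbit which misses the point given by the series with constant terms $a_{(j,1)},\dots,a_{(j,r)}$. Take $y$ in the product of these orbits. Then \emph{every conjugate of $y$ over $K$ is the value at $t$ of an ordinary branch}.

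For $y'\in\mathcal Y$, let $\psi_{y'}$ be the tuple of roots in $K(y')[[V]]$ of the $f_b(t_b(1+V_b),Y)$ with constant terms $y'$, and put
\[
\rho_{y'}=P(t(1+V),\psi_{y'}).
\]
The product of the $\rho_{y'}$ is $Q(t(1+V))$. So there is a $\beta$ satisfying~(\ref{eq:beta}) such that the coefficient $\xi$ of $V^\beta$ in $\rho_y$ is non-zero. Every conjugate $\xi'$ of $\xi$ over $K$ is the coefficient of $V^\beta$ in $\rho_{y'}$ for a conjugate $y'$ of $y$.

\medskip\noindent\emph{4. The product formula.} We first estimate $\xi'$ at $v$. Write $y'=\varphi(t)$ with $\varphi$ ordinary, and $P(Z,\varphi)=\sum_{\lambda\notin\Lambda'}u_\lambda Z^\lambda$. By the uniqueness of implicit functions, $\psi_{y'}=\varphi(t(1+V))$, so that
\[
\xi'=\sum_{\lambda\notin\Lambda'}u_\lambda\binom{\lambda}{\beta}t^\lambda.
\]
We have $\binom\lambda\beta\le2^{|\lambda|}$ and $E\cdot\lambda\ge(1+\delta)M$. By Lemma~\ref{lem:Eis}, (\ref{eq:logs}) and~(\ref{eq:cheap}), the general term has absolute value at most $\exp(-(1-O(\eta))E\cdot\lambda)$. Since $\sum_\lambda\exp(-\eta E\cdot\lambda)$ is finite and independent of $M$, we get
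\begin{equation}\label{eq:atv}
\log|\xi'|_v\le-(1+\delta)M+O(\eta M).
\end{equation}

For $w\ne v$ we expand $\rho_{y'}$ directly and find
\[
\log|\xi'|_w\le\max_{\lambda\in\Lambda}\log|t^\lambda|_w+\sum_b(|\beta_b|+1)\log R'_{b,w}+\epsilon_w,
\]
where $\epsilon_w=O(\eta M)$ if $w$ is archimedean and $\epsilon_w=0$ otherwise. The maximum is $0$ for $w\notin S$. For $w\in S$, by~(\ref{eq:logs}) and the definition of $\Lambda$, it is at most
\[
\frac Mn\sum_i\bigl(q_{i,w}+\gamma|q_{i,w}|\bigr)+\eta M.
\]
Summing over $w\ne v$ and using~(\ref{eq:beta}), we obtain
\begin{equation}\label{eq:awayv}
\sum_{w\ne v}\max_{\xi'}\log|\xi'|_w\le\Bigl(1+\frac\delta4\Bigr)M+C_0\sigma M+O(\eta M).
\end{equation}
The product formula for the norm of $\xi$, together with~(\ref{eq:atv}) and~(\ref{eq:awayv}), gives $0\le-\delta M/2+O(\eta M)$. This is false for small $\eta$. \qed

\subsection{Arbitrary covers}

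For $x\in\Gamma^n$, let $\Omega(x)$ be the subfield of $\Kset$ generated over $\Qbar$ by the roots of all orders of $x_1,\dots,x_n$.

\begin{prop}\label{prop:main}
Let $x_1,\dots,x_n\in\Gamma$ be small. Let $f\in\Qbar[X_1,\dots,X_n,Y]$ be monic in $Y$, with $f(0,Y)$ separable. Then every monic factor of $f(x,Y)$ in $\Kset[Y]$ has its coefficients in $\Omega=\Omega(x)$.
\end{prop}
\pf Put $x_i$ and $x_{i'}$ in the same class if $0<\lim h(x_i)/h(x_{i'})<\infty$. Let $T_g$ be the height of a member of the $g$-th class, and number the classes so that $\lim T_g/T_{g+1}=0$.

Modulo $\Kset_{T_g}^*$, the $g$-th class generates a non-zero free abelian group. The linear form $-\lim\log|\cdot|/T_g$ on this group is positive at each member $x_i$ of the class. It is therefore interior to a rational simplicial cone of linear forms which are all non-negative at these $x_i$. Take generators of the dual cone, divide them by a suitable integer, and lift them to products of roots of the $x_i$. This gives a block $t_g$ of scale $T_g$, with coordinates in $\Omega$, such that the members of the class can be written
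\[
x_i=c_i\,t_g^{\mu_i},\qquad c_i\in\Kset_{T_g}\cap\Omega,
\]
with non-zero vectors $\mu_i$ of non-negative integers.

Let $G_g(Z,Y)$ be obtained from $f$ on replacing $X_i$ by $x_i$, by $c_iZ^{\mu_i}$ or by $0$, according as $x_i$ is in an earlier class, in the $g$-th class or in a later one. Its coefficients lie in $\Kset_{T_g}\cap\Omega$. Put $p_0=f(0,Y)$ and $p_g=G_g(t_g,Y)$. Then $G_g(0,Y)=p_{g-1}$, and the last $p_g$ is $f(x,Y)$. We prove by induction on $g$ that
\begin{enumerate}
\item[(i)] $p_g$ is separable;
\item[(ii)] there are $f_1,\dots,f_g$ as in Proposition~\ref{prop:key} such that $p_g$ splits in $L_g$;
\item[(iii)] the monic factors of $p_g$ over $\Kset$ lie in $\Omega[Y]$.
\end{enumerate}
This is clear for $g=0$, with $L_0=\Kset$. Let $g\ge1$ and $F=\Kset_{T_g}$. The discriminant of $G_g$ is non-zero at $Z=0$, hence at $t_g$ by Lemma~\ref{lem:indep}. This gives (i).

Let $F'$ be the splitting field of $p_{g-1}$ over $F$, and let $R$ be the local ring of $F[Z]$ at the origin. The roots of $G_g$ lie in $F'[[Z]]$. Together with $F'$, they generate an $R$-algebra $B$. It is a domain containing $R$ and a quotient of a finite \'etale $R$-algebra, so it is finite \'etale over the normal ring $R$. The group $\Gal(F'/F)$ acts on $B$ through the coefficients of the series. Its ring of invariants $A$ lies in $F[[Z]]$, and Galois descent gives $B=A\otimes_FF'$. So $A$ is finite \'etale over $R$.

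Since $F$ is infinite, $A=R[\theta]$ for some $\theta$. Multiplying $\theta$ by a unit of $R$, we may assume that it is integral over $F[Z]$. Let $f_g\in F[Z,Y]$ be its minimal polynomial. Then $f_g(0,Y)$ is separable and has the root $\theta(0)\in F$. By Proposition~\ref{prop:key}, $L_g$ is a field.

By Lemma~\ref{lem:indep}, the map $Z\mapsto t_g$ embeds $F(Z)$ in $\Kset$. As $F$ is algebraically closed in $\Kset$, the algebra $F'\otimes_F\Kset$ is a field. It is the splitting field of $p_{g-1}$ over $\Kset$, so it embeds in $L_{g-1}$. Consequently
\[
B\otimes_R\Kset=(F'\otimes_F\Kset)[Y]/(f_g(t_g,Y))
\]
embeds in $L_g$. This gives (ii).

Let $H$ be a monic irreducible factor of $G_g$ in $F[Z,Y]$. It has a root in $B$, so $\Kset[Y]/(H(t_g,Y))$ embeds in $B\otimes_R\Kset$ and is a domain. Thus $H(t_g,Y)$ is irreducible over $\Kset$. It follows that every monic factor of $p_g$ over $\Kset$ has the form $H'(t_g,Y)$, where $H'$ is a monic factor of $G_g$ in $F[Z,Y]$. By induction $H'(0,Y)\in\Omega[Y]$. By Hensel's lemma, this factor of $p_{g-1}$ lifts to a monic factor of $G_g$ over $\Omega[[Z]]$, and the lift is unique over $\Kset[[Z]]$. So $H'\in\Omega[Z,Y]$, which gives (iii). \qed

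\begin{thm}\label{thm:main}
Let $S$ be a finite set of places of $K$, let $v\in S$ and let $\varepsilon>0$. Let $f\in K[X_1,\dots,X_n,Y]$ be irreducible and monic in $Y$, with $f(0,Y)$ separable. Then the points $x\in(\mathcal O_S^*)^n$ such that
\[
\log|x_i|_v\le-\varepsilon\,h(x_i)\qquad(1\le i\le n)
\]
and $f(x,Y)$ is reducible over $K$ lie in finitely many cosets $\{x^\mu=c\}$, with $0\ne\mu\in\Zset^n$ and $c\in K^*$.
\end{thm}
\pf Otherwise, since there are countably many cosets, some sequence of such points meets each coset only finitely often. It defines $x\in\Gamma^n$ with $x^\mu\notin\Qbar$ for $\mu\ne0$. Take $|\cdot|$ above $v$. The $x_i$ are small, and they are algebraically independent over $\Qbar$ by Lemma~\ref{lem:indep}. The polynomial $f(x,Y)$ has a proper monic factor over $\widehat K$, whose coefficients lie in $\Omega(x)$ by Proposition~\ref{prop:main}.

By Kummer theory, every non-trivial subextension of $\Omega(x)/\Qbar(x)$ is ramified along some divisor $x_i=0$. The splitting field of $f(x,Y)$ is unramified along these divisors, because the discriminant is non-zero at the origin. So the coefficients lie in $\Qbar(x)\cap\widehat K=K(x)$, which contradicts the irreducibility of $f$. \qed

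\section{Applications to power sums}\label{s:appl}

We begin with what Proposition~\ref{prop:main} says about products. Consider $k$ power sums, each with a dominant root at the same place $v$, and take $|\cdot|$ above $v$. Let $n_1,\dots,n_k$ be sequences of integers with $\lim n_i=\infty$. The $n_i$-th term of the $i$-th power sum, divided by its dominant part, has the form
\[
W_i=1+\sum_jc_{ij}x_{ij},\qquad x_{ij}=\tau_{ij}^{n_i},
\]
where the $x_{ij}$ are small. We call $z\in\Gamma^\rho$ a \emph{system of coordinates} if $z^\mu\notin\Qbar$ for $\mu\ne0$ and each $x_{ij}$ is a constant times a Laurent monomial in $z$. Such systems exist, since $\Gamma/\Qbar^*$ is torsion-free. By Lemma~\ref{lem:indep}, $\Qbar[z^{\pm1}]$ is then a ring of Laurent polynomials. We say that $n_i$ and $n_{i'}$ are \emph{linked} if $pn_i-p'n_{i'}$ is constant for some positive integers $p,p'$. This is an equivalence relation.

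\begin{lem}\label{lem:powers}
Let $e_i\ge1$, and assume that $W=\prod W_i^{e_i}$ is an $\ell$-th power in $\Kset$.
\begin{enumerate}
\item In any system of coordinates, every irreducible factor of $W$ in $\Qbar[z^{\pm1}]$ has multiplicity divisible by $\ell$.
\item The product of the $W_i^{e_i}$ over any class of linked indices is an $\ell$-th power in $\Kset$.
\end{enumerate}
\end{lem}
\pf Apply Proposition~\ref{prop:main} to $Y^\ell-\prod_i(1+\sum_jc_{ij}X_{ij})^{e_i}$. It shows that $W$ is an $\ell$-th power in $\Qbar(z^{1/N})$ for some $N$. The $N$-th power map of a torus is \'etale, whence the first assertion.

For the second, since $\Gamma$ is divisible, it suffices to show that $n_i$ and $n_{i'}$ are linked whenever $W_i$ and $W_{i'}$ share an irreducible factor. The Newton polytope of that factor is not a point, and it is a Minkowski summand of those of $W_i$ and $W_{i'}$. So the spans of the exponents of $W_i$ and of $W_{i'}$ meet non-trivially. This gives $a,a'\in\Qbar^*$ such that $a^{n_i}$ is not constant and $a^{n_i}/a'^{\,n_{i'}}$ is constant. Taking logarithms at a place where $|a|_w\ne1$, we see that $(n_i,n_{i'})$ lies on a fixed line for most $\nu$. Both coordinates are integers tending to infinity, so the slope is rational and positive. \qed

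\subsection{Case of a single power sum}

Let $U$ be a power sum whose quotients $\alpha_j/\alpha_1$ generate a torsion-free group, with basis $\tau=(\tau_1,\dots,\tau_\rho)$. Then
\[
U_n=c_1\alpha_1^n\,\Phi(\tau_1^n,\dots,\tau_\rho^n)
\]
for a Laurent polynomial $\Phi$. We call $U$ a \emph{formal $\ell$-th power} if $\Phi$ is a unit times an $\ell$-th power in the ring of Laurent polynomials over $\Qbar$.

\begin{thm}\label{thm:single}
Let $\ell$ be a prime. Let $U$ be as above, with a dominant root at some place, and assume that it is not a formal $\ell$-th power. Let $b\in K^*$ and let $e_1,\dots,e_k$ be positive integers prime to $\ell$. Then the equation
\[
U_{n_1}^{e_1}\cdots U_{n_k}^{e_k}=b\,y^\ell
\]
has only finitely many solutions with $y\in K^*$ and $n_1,\dots,n_k\ge0$ distinct. In particular, if $U$ is not a formal square, then~(\ref{eq:square}) has only finitely many solutions.
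\end{thm}
\pf Take an infinite sequence of distinct solutions. The indices which are constant for most $\nu$ can be absorbed in $b$. The others tend to infinity, and there is at least one. Since $\Gamma$ is divisible, Lemma~\ref{lem:powers} applies. By its second part we may assume that all the indices are linked. Then $n_i=a_i+p_ij$, where $j$ is a sequence of integers tending to infinity and the $(a_i,p_i)$ are distinct pairs of integers with $p_i\ge1$.

We shall use a theorem of Gourin~\cite{Go30}: if $H$ is absolutely irreducible and has at least three terms, then the number of factors of $H(z_1^N,\dots,z_\rho^N)$ is bounded independently of $N$. Replacing $\tau$ by a suitable root, we may therefore assume that each irreducible factor of $\Phi$ is, up to a unit, of one of two types:
\begin{enumerate}
\item[(a)] it has at least three terms and stays irreducible under every substitution $z\mapsto z^q$;
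\item[(b)] it is $z^\mu-u$, with $\mu$ primitive and $u\in\Qbar^*$.
\end{enumerate}
In the coordinates $z=\tau^j$, Lemma~\ref{lem:powers} says that all the multiplicities in
\begin{equation}\label{eq:product}
\prod_i\Phi(\tau^{a_i}z^{p_i})^{e_i}
\end{equation}
are divisible by $\ell$. We shall exhibit one which is not.

The group of roots of unity is divisible, so there is a retraction $\pi$ of $\Qbar^*$ onto it which kills $\tau_1,\dots,\tau_\rho$. Define the \emph{size} of a factor of type (a) to be the diameter of its Newton polytope, and that of a factor of type (b) to be the order of $\pi(u)$. The substitution $\vartheta:z\mapsto\tau z$ preserves types and sizes. The substitution $z\mapsto z^q$ turns a factor into a product of distinct factors of the same type. Their sizes are at most $q$ times the original one, with equality for at least one of them. Distinct factors give coprime products.

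Work in the $\Fset_\ell$-vector space whose basis is the set of irreducible Laurent polynomials up to units, and let $\mathcal D\ne0$ be the divisor of $\Phi$ in it. No non-zero power of $\vartheta$ fixes a basis element, as one sees by comparing two of its coefficients. So this space is a free $\Fset_\ell[\vartheta^{\pm1}]$-module. With $p=\max p_i$, the operator $\Theta=\sum_{p_i=p}e_i\vartheta^{a_i}$ is therefore injective.

Choose a type which occurs in $\mathcal D$, and let $s_0$ be the largest size of a component of $\mathcal D$ of that type. Then $\Theta\mathcal D$ has a component $H$ of this type and size. Let $H'$ be a factor of $H(z^p)$ of size $ps_0$. Modulo $\ell$, the terms of~(\ref{eq:product}) with $p_i<p$ do not contribute to the multiplicity of $H'$, and those with $p_i=p$ contribute the coefficient of $H$ in $\Theta\mathcal D$. This coefficient is non-zero, a contradiction. \qed

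\rmk The hypotheses hold, for every $\ell$, whenever $U$ has a dominant root and $\alpha_2/\alpha_1,\dots,\alpha_s/\alpha_1$ are multiplicatively independent, since $\Phi$ is then linear. This covers $1+2^n+3^n$ and every power sum with $s=2$. Formal squares have to be excluded: for them, $U_mU_n$ is a square as soon as $m\equiv n\pmod2$.

\subsection{Case of the sequences $a^n-1$}

Finiteness results for two factors with a common index are due to Luca and Walsh~\cite{LW02}. In the next theorem the indices are independent.

\begin{thm}\label{thm:an}
Let $a_1,\dots,a_k$ and $\ell$ be integers $\ge2$, and let $b\in\Qset^*$. The equation
\[
(a_1^{n_1}-1)\cdots(a_k^{n_k}-1)=b\,y^\ell
\]
has only finitely many solutions with $y\in\Qset$, $n_i\ge1$ and $a_1^{n_1},\dots,a_k^{n_k}$ distinct.
\end{thm}
\pf Take an infinite sequence of solutions. As before, we may assume that every $n_i$ tends to infinity. The $x_i=a_i^{-n_i}$ are small at the archimedean place. Choose coordinates $z$ in the group which they generate. Then $x_i=c_iz^{\mu_i}$, where the $c_i$ are positive rationals, $\mu_i\ne0$, and the pairs $(c_i,\mu_i)$ are distinct.

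Choose $i$ such that the greatest common divisor $p$ of the entries of $\mu_i$ is maximal, and write $\mu_i=p\mu$. Let $\zeta$ be a primitive $p$-th root of unity and let $c_i^{1/p}$ be the positive root. Then $1-\zeta c_i^{1/p}z^\mu$ is a simple factor of $1-x_i$. Suppose that it divides $1-x_{i'}$. Then $\mu_{i'}=p'\mu$ for an integer $p'$, which is positive because $x_i$ and $x_{i'}$ are both small, and $c_{i'}=\zeta^{p'}c_i^{p'/p}$. As $c_{i'}>0$, we get $p\mid p'$. Hence $p'=p$ and $i'=i$. So $\prod(1-x_i)$ has a simple factor, contrary to Lemma~\ref{lem:powers}. \qed

\subsection{Case of an arbitrary polynomial}

Corvaja and Zannier~\cite{CZ98} proved that $\{2^n+3^n\}$ is a universal Hilbert set, answering a question of Yasumoto~\cite{Ya87}. The following theorem extends this to any number of indices. For comparison, Zannier's general theorem on tori~\cite{Za10} needs no dominant root, but gives irreducibility only along suitable arithmetic progressions.

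\begin{thm}\label{thm:hilbert}
Let $U$ be a power sum over $K$ with multiplicatively independent roots. Assume that $\alpha_1$ is dominant at a place $v$ with $|\alpha_1|_v>1$. Let $f\in K[X_1,\dots,X_k,Y]$ be irreducible, of positive degree in $Y$. Then $f(U_{n_1},\dots,U_{n_k},Y)$ is irreducible over $K$ for all $(n_1,\dots,n_k)\in\Nset^k$ outside finitely many affine hyperplanes.
\end{thm}
\pf Otherwise there is a sequence $n=(n_1,\dots,n_k)$ of exceptions which meets each rational affine hyperplane only finitely often. Then $\lim\mu\cdot n=\pm\infty$ for every non-zero $\mu\in\Qset^k$. By Lemma~\ref{lem:indep}, the $ks$ elements $z_{ij}=\alpha_j^{n_i}$ are algebraically independent over $\Qbar$, and hence so are the $u_i=U_{n_i}=\sum_jc_jz_{ij}$. Put $\Omega=\Omega(z)$.

Let $g$ be an irreducible factor of $f$ over $\Qbar$. It suffices to show that $g(u,Y)$ is irreducible over $\Kset$. Indeed, every monic factor of $f(u,Y)$ over $\widehat K$ will then be defined over $\Qbar(u)\cap\widehat K=K(u)$, contrary to the choice of $n$. After rescaling $Y$ by the leading coefficient, we may assume that $g$ is monic in $Y$.

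Over $\Qbar(u)$, the field $\Qbar(z^{1/N})$ is the function field of the product of the hypersurfaces $\sum_jc_jZ_j^N=u_i$. These are geometrically irreducible, since $s\ge2$. So $\Qbar(u)$ is algebraically closed in $\Omega$, and $g(u,Y)$ is irreducible over $\Omega$.

Let $\Delta(X)$ be the discriminant of $g$. Among the exponents $\mu$ of $\Delta$, let $\mu_0$ maximize $\mu\cdot n$ for most $\nu$. Subdivide the cone
\[
\{y\in\Rset_{\ge0}^k:\ (\mu_0-\mu)\cdot y\ge0\ \text{ for all exponents }\mu\text{ of }\Delta\}
\]
into finitely many rational simplicial cones. One of them contains $n$ for most $\nu$. It has dimension $k$, so it is defined by inequalities $\xi_l\cdot y\ge0$, where $\xi_1,\dots,\xi_k$ is a basis of $\Qset^k$. Dividing the $\xi_l$ by an integer, we may assume that the $\mu_0-\mu$ and the standard basis vectors lie in $\sum_l\Nset\xi_l$. Fix a compatible system of roots of $\alpha_1$ and put
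\[
t_l=\alpha_1^{-\xi_l\cdot n}\quad(1\le l\le k),\qquad x_{ij}=(\alpha_j/\alpha_1)^{n_i}\quad(j\ge2).
\]
With $|\cdot|$ above $v$, these $ks$ elements are small. They are algebraically independent, and $\Omega(t,x)=\Omega$.

Each $u_i$ is a Laurent monomial in $t$ times $c_1+\sum_{j\ge2}c_jx_{ij}$. Hence $\Delta(u)$ is a Laurent monomial in $t$ times a polynomial in $(t,x)$ which does not vanish at the origin. Let $R$ be the local ring of $\Qbar[t,x]$ at the origin. The normalization of $R$ in $\Qbar(t,x)[Y]/(g(u,Y))$ is thus \'etale away from $t_1\cdots t_k=0$. By Abhyankar's lemma \cite[XIII, 5.2]{SGA1}, it becomes \'etale everywhere once the $t_l$ are replaced by suitable roots. It then has the form $R[Y]/(g')$, where $g'\in\Qbar[t,x,Y]$ is monic in $Y$ and separable at the origin. Over $\Qbar(t,x)$, the polynomials $g'$ and $g(u,Y)$ define the same algebra. So $g'$ is irreducible over $\Omega$, hence over $\Kset$ by Proposition~\ref{prop:main}, and the same holds for $g(u,Y)$. \qed

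\rmk The hyperplanes cannot be avoided, as $Y^2-X_1X_2$ shows.

\section{The equation $2^m+3^n+1=y^2$ and what the method leaves open}

Theorem~\ref{thm:main} needs one place at which all the coordinates are small. For $2^m+3^n+1=y^2$, it applies to $Y^2-1-X_1-X_2$ and its twists as long as $m\log2/(n\log3)$ stays away from $1$. When this ratio tends to $1$, no term dominates the other two by a fixed power of the height at any place, and we obtain nothing. For the same reason we cannot treat power sums without a dominant root, or products of two power sums which are dominated at different places only.

The $S$-unit hypothesis is essential. Let $a\ge2$ and $j\ge1$, and define the integer $b$ by $b+\sqrt{b^2-1}=(a+\sqrt{a^2-1})^j$. The points $x=(1/a,1/b)$ are Zariski dense and satisfy $\log|x_i|=-h(x_i)$, and yet
\[
Y^2-(1-X_1^2)(1-X_2^2)
\]
becomes reducible at every one of them.

Finally, the exponent $\ell$ is fixed in Theorems~\ref{thm:single} and~\ref{thm:an}, and our results are ineffective. Both Lemma~\ref{lem:indep} and Proposition~\ref{prop:key} draw their contradiction from many solutions at once, and so they give no bound for a single one.

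\begin{thebibliography}{99}

\bibitem{Bo83} E.~Bombieri, On Weil's ``th\'eor\`eme de d\'ecomposition'', \emph{Amer. J. Math.} 105 (1983), 295--308.

\bibitem{BV83} E.~Bombieri and J.~Vaaler, On Siegel's lemma, \emph{Invent. Math.} 73 (1983), 11--32.

\bibitem{BLS98} B.~Brindza, K.~Liptai and L.~Szalay, On products of the terms of linear recurrences, in \emph{Number Theory (Eger, 1996)}, de Gruyter, 1998, 101--106.

\bibitem{CZ98} P.~Corvaja and U.~Zannier, Diophantine equations with power sums and universal Hilbert sets, \emph{Indag. Math.} 9 (1998), 317--332.

\bibitem{CZ05} P.~Corvaja and U.~Zannier, $S$-unit points on analytic hypersurfaces, \emph{Ann. Sci. \'Ecole Norm. Sup.} 38 (2005), 76--92.

\bibitem{CZ13} P.~Corvaja and U.~Zannier, Finiteness of odd perfect powers with four nonzero binary digits, \emph{Ann. Inst. Fourier} 63 (2013), 715--731.

\bibitem{DNR26} Darsana N, P.~S.~Nair and S.~S.~Rout, Perfect powers with few digits and $S$-unit coefficients, arXiv:2610.08310.

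\bibitem{Ev84} J.-H.~Evertse, On sums of $S$-units and linear recurrences, \emph{Compositio Math.} 53 (1984), 225--244.

\bibitem{Ev95} J.-H.~Evertse, An explicit version of Faltings' Product Theorem and an improvement of Roth's lemma, \emph{Acta Arith.} 73 (1995), 215--248.

\bibitem{Fa91} G.~Faltings, Diophantine approximation on abelian varieties, \emph{Ann. of Math.} 133 (1991), 549--576.

\bibitem{FW94} G.~Faltings and G.~W\"ustholz, Diophantine approximations on projective spaces, \emph{Invent. Math.} 116 (1994), 109--138.

\bibitem{Fu09} C.~Fuchs, Polynomial-exponential equations involving multi-recurrences, \emph{Studia Sci. Math. Hungar.} 46 (2009), 377--398.

\bibitem{Go30} E.~Gourin, On irreducible polynomials in several variables which become reducible when the variables are replaced by powers of themselves, \emph{Trans. Amer. Math. Soc.} 32 (1930), 485--501.

\bibitem{SGA1} A.~Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental (SGA~1)}, Lecture Notes in Math. 224, Springer, 1971.

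\bibitem{LW02} F.~Luca and P.~G.~Walsh, The product of like-indexed terms in binary recurrences, \emph{J. Number Theory} 96 (2002), 152--173.

\bibitem{MR98} W.~L.~McDaniel and P.~Ribenboim, Square-classes in Lucas sequences having odd parameters, \emph{J. Number Theory} 73 (1998), 14--27.

\bibitem{Ri89} P.~Ribenboim, Square classes of Fibonacci and Lucas numbers, \emph{Portugal. Math.} 46 (1989), 159--175.

\bibitem{Vo96} P.~Vojta, Roth's theorem with moving targets, \emph{Amer. J. Math.} 118 (1996), 989--996.

\bibitem{WX26} J.~T.-Y.~Wang and Z.~Xiao, Families of unit equations and exponential Diophantine problems via integral points, arXiv:2604.26497.

\bibitem{We82} R.~Weissauer, Der Hilbertsche Irreduzibilit\"atssatz, \emph{J. Reine Angew. Math.} 334 (1982), 203--220.

\bibitem{Ya87} M.~Yasumoto, Hilbert irreducibility sequences and nonstandard arithmetic, \emph{J. Number Theory} 26 (1987), 274--285.

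\bibitem{Za10} U.~Zannier, Hilbert irreducibility above algebraic groups, \emph{Duke Math. J.} 153 (2010), 397--425.

\end{thebibliography}

\end{document}
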